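# A Converse to the Hodge Theorem for First Order Elliptic Operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$ we determine the natural elliptic operators of first order for which the dimension of the kernel is independent of the Riemannian metric. They are the operators acting on differential forms, and their kernels consist of harmonic forms. For every other such operator the kernel becomes arbitrarily large already on $S^3\times T^{n-3}$. For Dirac operators twisted by a tensor or spinor bundle and by a bundle with fixed connection we prove more. Unless the kernel computes cohomology with flat coefficients, it can be made arbitrarily large on every closed manifold by a local change of the metric.

## 1 Introduction

Hodge theory recovers the Betti numbers of a closed manifold from the kernel of $d+\delta$, although this operator is built from a Riemannian metric. Many other elliptic operators are built from the metric in the same way. Examples are the Dirac operator, its twists by the tensor bundles occurring in elliptic genera, the Rarita–Schwinger operator, and its analogues of higher spin. Their indices are topological invariants. Bär opens [4] by asking whether natural operators other than the Hodge Laplacian yield further invariants through their kernels.

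Most work on this question concerns the classical Dirac operator. Hitchin [12] found Berger metrics on $S^3$ with arbitrarily many harmonic spinors. Metrics with at least one harmonic spinor exist on every closed spin manifold of dimension $n\equiv0,\pm1$ mod 8 [12], $n\equiv3$ mod 4 [3], or $n\ge6$ [10]. See [11] for spheres, and [17] for an account in which dimensions 4 and 5 are listed as open. In dimension $n\equiv3$ mod 4, Bär [4] allows a twisting bundle with fixed connection. His theorem does not cover connections that vary with the metric, and $d+\delta$ shows that some restriction is necessary. For the Rarita–Schwinger operator, kernels were computed on special manifolds in [13], and [5] gives sequences of manifolds on which they grow.

We answer the question for all natural elliptic operators of first order. Let $V,V'$ be finite-dimensional unitary representations of $\mathrm{Spin}(n)$ and let $\sigma:\mathbb R^n\to\mathrm{Hom}(V,V')$ be linear and equivariant. On every Riemannian spin manifold the Levi-Civita connection defines the *natural operator*
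$$D=\sum_i\sigma(e_i)\nabla_{e_i}$$
between the associated bundles. It is elliptic if $\sigma(\xi)$ is invertible for $\xi\neq0$. We say that $V$ is *of form type* if all its irreducible summands occur in $\Lambda^*\mathbb C^n$.

**Theorem 2.1.** *Let $n\ge3$ and let $D$ be a natural elliptic operator.*

*(i) If $V$ is of form type, then on every closed Riemannian spin manifold $\ker D$ consists of the harmonic forms in the bundle associated with $V$.*

*(ii) Otherwise $\dim\ker D$ is an unbounded function of the metric on $S^3\times T^{n-3}$, with the spin structure given by a left invariant frame.*

Thus the only invariants that arise are sums of Betti numbers and of the numbers $b^\pm$ in the middle degree.

For Dirac operators the alternative holds on each individual manifold. Let $E$ be an irreducible representation of $\mathrm{Spin}(n)$ and let $F$ be a Hermitian bundle with metric connection. We write $D^{E\otimes F}$ for the Dirac operator twisted by $F$ and by the bundle associated with $E$. When the metric changes, the connection on $E$ changes with it and the connection on $F$ stays fixed. The *spin representations* are the spinor module $\Sigma$ for odd $n$ and its halves $\Sigma^\pm$ for even $n$.

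**Theorem 6.1.** *Let $D$ be a self-adjoint elliptic operator of first order on a closed Riemannian manifold $M$ of dimension $n\ge3$. Suppose that $D=D^{E\otimes F}$ over a non-empty open set $U$. If $n$ is even, suppose that $D$ is odd for a grading which over $U$ is the chirality grading.*

*If $E$ is not a spin representation, or if $F$ is not flat over $U$, then $\dim\ker D$ can be made arbitrarily large by changing the metric in a compact subset of $U$.*

**Corollary 6.2.** *On a closed spin manifold of dimension $n\ge3$ the following are equivalent:*

*(a) $\dim\ker D^{E\otimes F}$ is independent of the metric;*

*(b) it is a bounded function of the metric;*

*(c) $E$ is a spin representation and $F$ is flat.*

In case (c) the operator is a direct summand of $d+\delta$ with coefficients in $F$. So this is the only exception.

With $E$ trivial, Theorem 6.1 covers the Dirac operators of spin, $\mathrm{spin}^c$ and $\mathrm{spin}^h$ manifolds. This includes the four-dimensional $\mathrm{spin}^c$ problem raised in [4]. Both theorems fail for $n=2$, since $S^2$ has no harmonic spinors for any metric. For symbols which are not of Dirac type we prove unboundedness only on the manifold in Theorem 2.1.

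Theorem 2.1 is proved in Section 2. It rests on explicit solutions on Berger spheres which solve all natural equations of spin greater than 1 at once.

The proof of Theorem 6.1 has three parts.

- In Section 3 we glue small pieces into $M$, following the idea of [3, 4], but in families. Pieces without kernel may shrink to a point. The resulting families of metrics can have non-zero index, even though the space of metrics is contractible.
- In Section 4 we show that rapidly oscillating metrics act on the operator like potentials. The potential produced by the Levi-Civita connection vanishes exactly when $E$ is a spin representation. In Section 5 we find families of potentials with non-zero index.
- In Section 6 we combine many pieces and detect a large kernel by characteristic classes. These obstructions are due to Koschorke [15] in even dimensions and to Müller [19] in odd dimensions. In odd dimensions we obtain enough classes by permuting the pieces.

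For spin geometry we refer to [16].

## 2 Natural Operators

In any representation of $\mathrm{Spin}(n)$ let $J_{jk}$ be the action of the Lie algebra element $\frac12e_je_k$, which rotates $e_j$ towards $e_k$. In an orthonormal frame we have $\nabla=d+\sum_{j<k}\omega_{jk}J_{jk}$, where
$$2\omega_{jk}(e_i)=g([e_i,e_j],e_k)-g([e_j,e_k],e_i)+g([e_k,e_i],e_j).\tag{2.1}$$

Call $j$ a *weight* if $ij$ is an eigenvalue of $J_{12}$. By the theorem of the highest weight, a representation is of form type exactly when its weights lie in $\{0,\pm1\}$. An irreducible representation is a spin representation exactly when $J_{12}^2=-\frac14$. Since $\sigma(e_3)$ is invertible and commutes with $J_{12}$, the representations $V$ and $V'$ have the same weights.

**Proof of Theorem 2.1 (i).** Embed $V$ and $V'$ in $\Lambda^*\mathbb C^n\otimes\mathbb C^N$. Let $\pi_p$ be the projection onto $p$-forms. Let $\mathcal A_k$ be spanned by the operators $w\pi_p$ and $*w\pi_p$, where $w$ is an alternating word of length $k$ in $d$ and $\delta$. Then $\mathcal A_k\mathcal A_l\subset\mathcal A_{k+l}$, and the projections onto $V$ and $V'$ are matrices over $\mathcal A_0$.

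The representation $\mathbb C^n\otimes\Lambda^p$ is the sum of $\Lambda^{p+1}$, $\Lambda^{p-1}$ and irreducible summands having the weight 2. Hence $D$ and $D^*$ are matrices over $\mathcal A_1$. In particular they commute with the Hodge Laplacian $\Delta$ and annihilate harmonic forms.

For $k\ge1$ an element of $\mathcal A_k$ with vanishing principal symbol is zero. To see this, split $\Lambda^*=\Lambda^*\xi^\perp\oplus\xi\wedge\Lambda^*\xi^\perp$. For fixed $p$ the symbols of the four generators occupy four different blocks. One of these symbols vanishes only if the word first applies $d$ to $n$-forms or $\delta$ to functions, and then the operator vanishes too.

The eigenvalues $\mu_1,\dots,\mu_s>0$ of $\sigma(\xi)^*\sigma(\xi)$ are the same for all unit vectors $\xi$. Thus $\prod_i(D^*D-\mu_i\Delta)$ has zero symbol on $V$, and so it is zero. If $D\psi=0$, then $\Delta^s\psi=0$, and $\psi$ is harmonic. $\square$

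**Proof of Theorem 2.1 (ii).** Let $X_1,X_2,X_3$ be left invariant vector fields on $S^3$ with $[X_1,X_2]=X_3$ and its cyclic permutations. Take the product of a flat torus and the Berger metric with orthonormal frame $X_1,X_2,X_3/\ell$.

Write $\sigma_i=\sigma(e_i)$ and $(J_1,J_2,J_3)=(J_{23},J_{31},J_{12})$. By (2.1), on sections which are constant along the torus,
$$D=\sigma_1X_1+\sigma_2X_2+\frac1\ell\sigma_3X_3+\frac\ell2(\sigma_1J_1+\sigma_2J_2)+\Big(\frac1\ell-\frac\ell2\Big)\sigma_3J_3 .$$
Put $J_\pm=J_1\mp iJ_2$, and define $\sigma_\pm$ and $X_\pm$ in the same way. Let $j$ be the largest weight, and let $v\in V$ be non-zero with $J_3v=ijv$.

Both $J_+$ and $\sigma_+$ raise weights by one, so both annihilate $v$. Equivariance gives $[J_-,\sigma_+]=-2i\sigma_3$. Therefore
$$(\sigma_1J_1+\sigma_2J_2)v=\tfrac12\sigma_+J_-v=i\sigma_3v .$$
For $\nu\in\frac12\mathbb N$ the Peter–Weyl theorem provides a space of dimension $2\nu+1$ of functions $f$ with $X_+f=0$ and $X_3f=i\nu f$. For these functions
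$$D(fv)=i\Big(\frac{\nu+j}{\ell}-\frac{(j-1)\ell}{2}\Big)f\,\sigma_3v .$$
If $j>1$, choose $\ell^2=2(\nu+j)/(j-1)$. Then $\dim\ker D\ge2\nu+1$.

If $j\le1$, the weight $\frac12$ occurs, because $V$ is not of form type. The $(-1)$-eigenspaces of $-1\in\mathrm{Spin}(3)$ in $V$ and $V'$ are then multiples of the spinor module of $\mathrm{Spin}(3)$. By Schur's lemma, $D$ acts between them as the Dirac operator of $S^3$ tensored with a constant matrix. Its kernel is unbounded on Berger spheres by [12]. $\square$

## 3 The Gluing Theorem

In this section we attach an index to a family of operators on $\mathbb R^n$ and show that it can be transplanted into $M$. For even $n$ the grading is denoted by $\Gamma$. All first order operators and potentials are then understood to be odd, and the maps called $\iota$ and $\Phi$ to be even.

Let $V=\Sigma\otimes V_0$ with a Hermitian vector space $V_0$. Let $c_j=c(e_j)$ be Clifford multiplication, so that $c_j^2=-1$, and put $D_0=\sum c_j\partial_j$. Let $\mathcal H\subset L^{2n/(n-2)}$ be the completion of $C_c^\infty(\mathbb R^n,V)$ in the norm $\|\nabla\psi\|_{L^2}$. Then $D_0:\mathcal H\to L^2$ is an isometric isomorphism. Its inverse $G$ is convolution with a kernel homogeneous of degree $1-n$.

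**Definition.** A *family* over a finite CW pair $(P,P_0)$ consists of formally self-adjoint elliptic first order operators $L_\lambda$, $\lambda\in P$, such that

- the coefficients depend continuously on $\lambda$ in $C^\infty$;
- $L_\lambda=D_0$ outside a fixed ball;
- $L_\lambda:\mathcal H\to L^2$ is invertible for $\lambda\in P_0$.

If $\psi$ lies in $\mathcal H$ or in $L^2$ and $D_0\psi$ has compact support, then $\psi=GD_0\psi=O(|x|^{1-n})$. Hence $L_\lambda$ has the same kernel in $\mathcal H$ and in $L^2$, and it is Fredholm of index zero.

A *probe* for $L$ is a linear map $\iota:W\to C_c^\infty$ such that $\iota^*$ is injective on $\ker L$. Here $W$ is a finite-dimensional Hermitian space, graded if $n$ is even. Put
$$A=L+i\iota\iota^*,\qquad u=1-2i\,\iota^*A^{-1}\iota .$$
This is the scattering matrix formula of [18]. The same definitions apply on a closed manifold, with $H^1$ in place of $\mathcal H$.

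**Lemma 3.1.** *The operator $A$ is invertible, $u$ is unitary, and $\ker(u+1)\cong\ker L$. If $n$ is even, then $\Gamma u$ is an involution and*
$$K:=\ker(u+\Gamma)\cong\{(\psi^+,w^-):L^+\psi^+=\iota w^-\}.$$
*In particular the projection $K\to W^-$ has kernel isomorphic to $\ker L^+$.*

**Proof.** If $A\psi=0$, the imaginary part of $\langle\psi,A\psi\rangle$ gives $\iota^*\psi=0$. Then $L\psi=0$ and hence $\psi=0$. As $A$ has index zero, it is invertible.

It follows that $(\psi,w')\mapsto w=w'+i\iota^*\psi$ maps the solutions of $L\psi=\iota w'$ isomorphically onto $W$, and that $uw=w'-i\iota^*\psi$. Since $\langle\iota^*\psi,w'\rangle=\langle\psi,L\psi\rangle$ is real, $u$ is unitary. Moreover $uw=-w$ means $w'=0$.

For even $n$, the symmetry $(\psi,w')\mapsto(-\Gamma\psi,\Gamma w')$ gives $u\Gamma u=\Gamma$. The equation $uw=-\Gamma w$ means $w'\in W^-$ and $\iota^*\psi^-=0$, and these conditions force $\psi^-=0$. $\square$

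By compactness every family has a continuous probe $\iota_\lambda$ which vanishes on $P_0$. The *index* of the family is
$$[u]\in K^1(P,P_0)\quad(n\text{ odd}),\qquad[K]-[W^-]\in K^0(P,P_0)\quad(n\text{ even}).$$
The latter is the usual index bundle of $L^+$. Two probes are joined by $\cos t\,\iota\oplus\sin t\,\iota'$, so the index does not depend on the probe. We call the family *essential* if the rational Chern character of its index is non-zero.

Two operations preserve the index. One is a perturbation which is uniformly small in the operator norm $\mathcal H\to L^2$. The other is the passage from $L$ to $\Phi^*L\Phi$, where $\Phi$ is an invertible matrix function equal to 1 outside a compact set. Indeed, the probe $\Phi^*\iota$ then gives the same $u$.

Now let $M,D,U,E,F$ be as in Theorem 6.1. Choose coordinates centred at a point of $U$ and a local unitary trivialization of $F$. Deform the metric so that it is Euclidean near $0$. Let $\Theta(x)=R^F_x(\partial_1,\partial_2)$ and $\Theta=\Theta(0)$. If $F$ is not flat over $U$, we arrange that $\Theta\ne0$. Put $V_0=E\otimes F_0$, where $F_0$ is the fibre of $F$ at $0$.

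Let $a:\mathbb R^n\to \mathrm{GL}^+(n)$ and $f:\mathbb R^n\to\mathbb R$ be smooth, with $a-1$ and $f$ compactly supported. Consider the metric with orthonormal frame $e_i=\sum_ja_{ij}\partial_j$ and the connection $d+f\Theta\,dx_3$ on $F_0$. Write the twisted Dirac operator in this frame, and conjugate it by the square root of the volume density. It becomes
$$D_{a,f}=\sum_ic_i\big(e_i+\tfrac12\operatorname{div}e_i+fa_{i3}\Theta\big)+\operatorname{Herm}\sum_i\sum_{j<k}\omega_{jk}(e_i)\,c_i\big(\tfrac12c_jc_k+J_{jk}\big).\tag{3.1}$$
Here div is the Euclidean divergence and Herm denotes the Hermitian part. From now on $J_{jk}$ acts on $E$.

**Proposition 3.2.** *Under the assumptions of Theorem 6.1 there is an essential family of the form $D_{a_\lambda,f_\lambda}$.*

We postpone the proof to Sections 4 and 5. Fix such a family and a probe for it.

*Rescaling* by $r>0$ replaces $a$, $f$, $\iota w$ by $a(x/r)$, $r^{-1}f(x/r)$, $r^{-(n+1)/2}(\iota w)(x/r)$. The substitution $\psi\mapsto r^{-(n-1)/2}\psi(x/r)$ shows that this changes neither $u$ nor the best constant in
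$$\|\nabla\psi\|_{L^2}\le C\|A\psi\|_{L^2}.\tag{3.2}$$
We may therefore assume that all data are supported in a compact subset of the open unit ball.

Let $X$ be the union of $P$ and the cone over $P_0$. We write its points as $(\lambda,s)$, with $s=1$ on $P$ and $s=0$ at the vertex. To $(\lambda,s)$ we assign the operator $D_{a_\lambda,f_\lambda}$ rescaled by $s$, and to the vertex we assign $D_0$. The probe vanishes on the cone, where $u=1$. Thus the index becomes a class on $X$, and (3.2) holds uniformly on $X$.

**Definition.** A *configuration* consists of a finite covering $\tilde Y\to Y$ of a finite CW complex, a map $\kappa:\tilde Y\to X$, and a map $o:\tilde Y\to\mathbb R^n$ which is injective on each fibre. It defines a unitary automorphism
$$u^Y_y=\bigoplus_{\tilde y\mapsto y}u_{\kappa(\tilde y)}$$
of the bundle $W^Y$ with fibres $\bigoplus_{\tilde y\mapsto y}W$.

**Theorem 3.3** (*Gluing Theorem*). *For every configuration there are metrics $g_y$, $y\in Y$, equal to the given metric outside a compact subset of $U$, with the following property. For suitable probes, the unitaries of the operators $D_{g_y}$ form a continuous automorphism of $W_0\oplus W^Y$. It is homotopic to $u_0\oplus u^Y$, where $u_0$ is a constant unitary of a fixed space $W_0$. For even $n$ the homotopy preserves the relation $u\Gamma u=\Gamma$.*

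**Proof.** Since $\ker D$ is finite-dimensional, $D$ has a probe $\iota_0$ on a space $W_0$ which vanishes on a small Euclidean ball $B$ about $0$. Let $A_0$ and $u_0$ be the corresponding operators.

Shrink $B$ so that (3.2) remains uniformly valid when $\Theta$ is replaced by $\Theta(o)$ for any $o\in B$. After a homothety all centres $o(\tilde y)$ lie in $\frac12B$.

*Step 1. The metrics.* Let $\epsilon>0$ be small. For $\tilde y$ over $y$ with $\kappa(\tilde y)=(\lambda,s)$ and $s>0$, put $o=o(\tilde y)$, $r=\epsilon s$ and $\hat x=(x-o)/r$. On the ball $B(o,r)$ we use the frame $a_\lambda(\hat x)$.

To produce the term containing $f_\lambda$ we move $F$ by a diffeomorphism. Let $\chi$ be a cut-off function in the unit ball which equals 1 on the supports of all $f_\lambda$. Put
$$v=r^2\big(f_\lambda(\hat x)\cos\theta\,\partial_1+\chi(\hat x)\sin\theta\,\partial_2\big),\qquad\theta=2r^{-5}x_3 .$$
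The map $\phi=\mathrm{id}+v$ preserves the planes parallel to the $(x_1,x_2)$-plane. On each of them it is $C^1$-close to the identity, so $\phi$ is a diffeomorphism.

Identify $\phi^*F$ with $F$ by parallel transport $T_t$ along $t\mapsto x+tv(x)$. The connection form then changes by
$$\int_0^1T_t^{-1}R^F_{x+tv}(v,\,dx+t\,dv)\,T_t\,dt=r^{-1}f_\lambda(\hat x)\,\Theta(o)\,dx_3+O(1).$$

Do this at all points of the fibre over $y$. Let $D_y$ be the operator for the new frame and the pulled back connection, normalized as in (3.1). It is unitarily equivalent to $D_{g_y}$, where $g_y$ is the push-forward of the new metric under these diffeomorphisms.

Near $o$, the operator $D_y$ is the model operator of $\kappa(\tilde y)$, formed with $\Theta(o)$ and rescaled by $\epsilon$, plus a potential $Z_y$. This potential is bounded independently of $y$ and $\epsilon$. Let $\iota_{\tilde y}$ be the rescaled probe at $o$. Define $A_y$ using $\iota_0\oplus\bigoplus\iota_{\tilde y}$.

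*Step 2. A uniform estimate.* Fix $\rho>0$ so small that the balls $B(o,\rho)$ belonging to each fibre are disjoint and lie in $B$. Poincaré's inequality allows us to require also that $Z_y$ can be absorbed in (3.2) for sections supported in these balls.

Choose a logarithmic cut-off function $\beta$ which equals 1 on the balls $B(o,\epsilon)$ and is supported in the balls $B(o,\rho)$. Then $\|d\beta\|_{L^n}\to0$ as $\epsilon\to0$, and $[A_y,\beta]=c(d\beta)$.

Apply (3.2) to $\beta\psi$ and the invertibility of $A_0$ to $(1-\beta)\psi$. By the Hölder and Sobolev inequalities,
$$\|\psi\|_{H^1}\le C\big(\|A_y\psi\|_{L^2}+\|d\beta\|_{L^n}\|\psi\|_{H^1}\big).$$
Hence for small $\epsilon$ the operators $A_y$ have uniformly bounded inverses. In particular $\iota_0\oplus\bigoplus\iota_{\tilde y}$ is a probe for $D_y$.

*Step 3. Continuity.* For fixed $\psi\in H^1$ the map $y\mapsto A_y\psi\in L^2$ is continuous. This needs proof only where some $s$ tends to zero. There the probe vanishes, and
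$$\|(D_y-D)\psi\|_{L^2(B(o,r))}\le C\big(\|\nabla\psi\|_{L^2(B(o,r))}+\|\psi\|_{L^{2n/(n-2)}(B(o,r))}\big)\to0.\tag{3.3}$$
By Step 2 the inverses $A_y^{-1}$ are strongly continuous. So the unitaries $u_y$ depend continuously on $y$.

*Step 4. The limit $\epsilon\to0$.* By Sobolev's inequality $\iota_{\tilde y}^*$ has norm $O(\epsilon^{1/2})$ on $H^1$.

Let $w$ lie in the summand belonging to $\tilde y$, and let $\psi=A^{-1}\iota w$ be the solution for the model operator. It is uniformly bounded in $L^2$, by (3.2) and the decay $O(|x|^{1-n})$. Its rescaling $\psi_\epsilon$ therefore has $L^2$-norm $O(\epsilon^{1/2})$. With a fixed cut-off function $\beta_0$ in $B(o,\rho)$, equal to 1 near $o$, we obtain
$$A_y(\beta_0\psi_\epsilon)=\iota_{\tilde y}w+O_{L^2}(\epsilon^{1/2}).$$
Thus $A_y^{-1}\iota_{\tilde y}w-\beta_0\psi_\epsilon\to0$ in $H^1$.

For $w\in W_0$ the section $A_0^{-1}\iota_0w$ is smooth. By (3.3) and Step 2 we get $A_y^{-1}\iota_0w\to A_0^{-1}\iota_0w$ in $H^1$.

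Consequently $u_y$ converges uniformly to the direct sum of $u_0$ and the unitaries of the model operators. Deforming $\Theta(o)$ to $\Theta(0)$ along the segment from $o$ to $0$ turns this sum into $u_0\oplus u^Y$. Nearby unitaries are homotopic, and so are nearby self-adjoint involutions $\Gamma u$. This proves the theorem. $\square$

## 4 The Oscillations

The aim of this section is to imitate potentials by the operators (3.1).

**Definition.** A real vector space $\mathcal Q$ of Hermitian endomorphisms of $V$ is *attainable* if the following holds. For every continuous family $Q_\lambda\in C_c^\infty(\mathbb R^n,\mathcal Q)$ over a compact space, the operators $D_0+Q_\lambda$ are a uniform limit, in the norm $\mathcal H\to L^2$, of continuous families $\Phi_\lambda^*D_{a_\lambda,f_\lambda}\Phi_\lambda$. All supports are to lie in a fixed compact set.

Let $\mathcal P$ be the real span of the Clifford monomials of degree $\equiv3$ mod 4. These are Hermitian endomorphisms of $\Sigma$.

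**Proposition 4.1.** *Under the assumptions of Theorem 6.1 there is a non-zero orthogonal projection $\Pi$ of $V_0$ such that $\mathcal P\otimes\Pi$ is attainable.*

The tool is a two-scale expansion of the kind familiar from homogenization [6]. Let $h$, $B$, $C$ be trigonometric polynomials in $y\in\mathbb R^n$ with coefficients in $C_c^\infty(\mathbb R^n_x)$. We evaluate them at $y=x/\epsilon^2$. Write $\langle\cdot\rangle$ for the mean over $y$. The operator $D_y=\sum c_j\partial_{y_j}$ is invertible on trigonometric polynomials of mean zero.

**Lemma 4.2.** *Suppose that $\langle B\rangle=0$, that $\sum_j\partial_{y_j}h_{ij}=0$, and that*
$$L_\epsilon=D_0+\epsilon\sum c_ih_{ij}\partial_j+\epsilon^{-1}B+C+O(\epsilon),$$
*where the last term is a potential supported in a fixed compact set. Then there are invertible matrix functions $\Phi_\epsilon$, equal to 1 outside a fixed compact set, such that in the norm $\mathcal H\to L^2$*
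$$\Phi_\epsilon^*L_\epsilon\Phi_\epsilon\longrightarrow D_0+\langle C\rangle-\langle BD_y^{-1}B\rangle.$$
*The construction is continuous and uniform in compact parameters.*

**Proof.** Put
$$S=-D_y^{-1}B,\qquad R=BS+C+\sum c_ih_{ij}\partial_{y_j}S,\qquad S'=D_y^{-1}(\langle R\rangle-R),$$
and let $\Phi_\epsilon=1+\epsilon S+\epsilon^2S'$. In $L_\epsilon\Phi_\epsilon$ the terms of order $\epsilon^{-1}$ cancel. What remains is $D_0+\langle R\rangle$ plus a first order operator with compactly supported coefficients of size $O(\epsilon)$. Multiplication by $\Phi_\epsilon^*$ preserves this form. The last term of $R$ has mean zero, by integration by parts. $\square$

Define $[q,q']_\xi=q\,c(\xi)\,q'-q'\,c(\xi)\,q$. For $B=q\cos(\xi\cdot y)+q'\sin(\xi\cdot y)$ one finds
$$-\langle BD_y^{-1}B\rangle=-\frac1{2|\xi|^2}[q,q']_\xi.\tag{4.1}$$
Waves whose frequencies have different lengths contribute additively to means of bilinear expressions.

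Below, $\chi$ denotes a cut-off function equal to 1 on the supports of the other coefficient functions. Apply Lemma 4.2 to
$$D_0+Q+\epsilon^{-1}\big(\varphi\,q\cos(\xi\cdot y)+\chi\,q'\sin(\xi\cdot y)\big),$$
where $\varphi\in C_c^\infty$ is arbitrary. For each fixed $\epsilon$ the potential can be approximated as well as we like. Hence, if $\mathcal Q$ is attainable and $q,q'\in\mathcal Q$, then $\mathcal Q+\mathbb R[q,q']_\xi$ is attainable. After finitely many steps, *every attainable space lies in an attainable space which is closed under all these brackets.*

We shall use three brackets. Different letters denote different indices, and $I,I'$ are disjoint index sets of odd size which do not contain $j$:
$$[c_I,c_{I'}]_{e_j}=2c_Ic_jc_{I'},\qquad[c_ic_jc_k,c_ic_jc_l]_{e_j}=2c_kc_jc_l,\qquad[c_i,c_ic_jc_k]_{e_j}=-2c_k.\tag{4.2}$$
Commuting factors acting on $V_0$ are simply multiplied.

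Next we compute the effect of one wave in the metric. Let $a=1+\epsilon h$, where $h$ is a symmetric matrix depending on $y_1$ whose first row vanishes. By (2.1) and (3.1), the operator $D_{a,0}$ has the form required in Lemma 4.2. Derivatives of the amplitudes with respect to $x$ contribute only $O(\epsilon)$, so we may treat the amplitudes as constants.

For $k,l\ge2$ we then have $[e_k,e_l]=0$ and $[e_1,e_k]=\sum N_{kl}e_l$, where $N=\epsilon^{-1}h'-h'h+O(\epsilon)$. Hence, up to $O(\epsilon)$,
$$\omega_{kl}(e_1)=\tfrac12[h,h']_{kl},\qquad\omega_{1l}(e_k)=-\epsilon^{-1}h'_{kl}+\tfrac12(h^2)'_{kl}.$$
Put $Z(h)=\sum h_{kl}c_kJ_{1l}$. For $h=\alpha\cos y_1+\beta\sin y_1$ we obtain
$$B=-Z(h'),\qquad\langle C\rangle=\tfrac12c_1\sum_{k<l}[\alpha,\beta]_{kl}\big(\tfrac12c_kc_l+J_{kl}\big).\tag{4.3}$$
By (4.1), $-\langle BD_y^{-1}B\rangle=\frac12c_1[Z(\alpha),Z(\beta)]$.

Take $\alpha=E_{22}$ and $\beta=E_{23}+E_{32}$, where $E_{kl}$ are the elementary matrices. Since $[J_{12},J_{13}]=J_{23}$,
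$$[Z(\alpha),Z(\beta)]=[c_2J_{12},\,c_2J_{13}+c_3J_{12}]=-J_{23}+2c_2c_3J_{12}^2 .$$
The limiting potential is therefore
$$c_1c_2c_3\big(J_{12}^2+\tfrac14\big).\tag{4.4}$$
It vanishes exactly when $E$ is a spin representation.

**Proof of Proposition 4.1.** It suffices to find a bracket-closed attainable space $\mathcal Q$ which contains $c(\Lambda^3\mathbb R^n)\otimes\Pi$. The first identity in (4.2) then supplies the degrees $7,11,\dots$.

*Case 1. $E$ is not a spin representation.* Consider the span of the elements (4.4), formed with all orthonormal triples, and choose a basis among them.

For the $\nu$-th basis element use the wave above in the corresponding frame. Give it a frequency of length $\nu$ and amplitudes $\varphi_\nu\alpha$ and $\chi\beta$. Superimposing these waves yields the sum of the basis elements with the arbitrary coefficients $\nu\varphi_\nu$. So the span is attainable. Let $\mathcal Q$ be its bracket closure.

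If $n=3$ and $E$ has spin $j\neq\frac12$, the sum of (4.4) over the cyclic permutations is $c_1c_2c_3\big(\frac34-j(j+1)\big)\ne0$. We take $\Pi=1$.

Let $n\ge4$ and $T=J_{12}^2+\frac14\neq0$. Let $\mathcal T_r$ be the set of triples $I$ with $c_IT^r\in\mathcal Q$. By (4.2), if $ijk\in\mathcal T_r$ and $ijl\in\mathcal T_s$, then $jkl\in\mathcal T_{r+s}$. For distinct $k,l,m\ge3$ we find successively
$$12k\in\mathcal T_1,\qquad1kl,\ 2kl\in\mathcal T_2,\qquad12k\in\mathcal T_3,\qquad12k,\ 1kl,\ 2kl,\ klm\in\mathcal T_4 .$$
Thus $c(\Lambda^3)\otimes T^4\subset\mathcal Q$. The same holds for all conjugates of $T$ under $\mathrm{Spin}(n)$. By Schur's lemma the average of their fourth powers is a positive multiple of the identity. Again we take $\Pi=1$.

*Case 2. $E$ is a spin representation and $\Theta\neq0$.* Number the pairs $(k,l)$ of distinct indices different from 3 by $\nu=1,2,\dots$, and put
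$$h=\chi\sum_\nu E_{ll}\cos(\nu y_k),\qquad f=\varphi_0+\epsilon^{-1}\sum_\nu\varphi_\nu\cos(\nu y_k).$$
Here $a_{i3}=\delta_{i3}$. By (4.3) the $\nu$-th wave of $B$ is
$$\varphi_\nu c_3\Theta\cos(\nu y_k)+\nu\chi\,c_lJ_{kl}\sin(\nu y_k).$$
By (4.1) the limiting potential is $\varphi_0c_3\Theta-\sum\varphi_\nu c_3c_kc_lJ_{kl}\Theta$. So there is a bracket-closed attainable space $\mathcal Q$ containing $c_3\Theta$ and all $c_3c_kc_lJ_{kl}\Theta$.

By (4.2) it contains $c_lJ_{kl}\Theta^2$ and $c_kJ_{kl}\Theta^2$. Since $J_{kl}^2=-\frac14$, it contains $c_3c_kc_l\Theta^4$. Repeated brackets with $c_3\Theta$ give $c_l\Theta^5$, $c_3c_kc_l\Theta^6$, and so on.

The projection $\Pi$ onto the image of $\Theta$ is a real linear combination of $\Theta^4,\Theta^6,\dots$. Hence $c_3c_kc_l\Pi\in\mathcal Q$. The second identity in (4.2) gives the remaining triples. $\square$

## 5 The Model Families

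**Proposition 5.1.** *For $V=\Sigma$ and every $n\ge3$ there is an essential family $D_0+Q_\lambda$ with $Q_\lambda\in C_c^\infty(\mathbb R^n,\mathcal P)$.*

This implies Proposition 3.2. Indeed, the index of $D_0+Q_\lambda\otimes\Pi$ is $\operatorname{rank}\Pi$ times that of $D_0+Q_\lambda$. By Proposition 4.1 and the invariance properties of the index, it is also the index of a family $D_{a_\lambda,f_\lambda}$.

We use the following notation. The spinor module of $\mathbb C^m=\mathbb R^{2m}$ is $\Lambda^*\mathbb C^m$. For an orthonormal frame with $e_{2a}=ie_{2a-1}$ let $s_a=\pm i\,e_{2a-1}e_{2a}$, with the sign chosen so that $s_a=1$ on $\Lambda^0$. These involutions commute, and $\Lambda^k$ is the subspace on which exactly $k$ of them equal $-1$.

Let $\mathrm{Sp}(1)$ act on $\mathbb C^2=\mathbb H$ by left multiplication, and trivially on the other coordinates. The stabilizer of the complex structure is the circle $\operatorname{diag}(e^{i\vartheta},e^{i\vartheta},1,\dots,1)$. Rotating a $\mathrm U(m)$-invariant object therefore gives a family over $S^2=\mathrm{Sp}(1)/\mathrm U(1)$.

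**Proof for $n=2m+1$.** We first work on $S^n\subset\mathbb C^{m+1}$. The potential will be the 3-form familiar from Berger metrics [3].

Spinors on $S^n$ are functions with values in $\Lambda^{\rm even}\mathbb C^{m+1}$, and $c(v)=v\cdot x$. The Dirac operator $D_S$ has eigenvalues $\pm(\frac n2+k)$, $k\ge0$ [2]. The eigenspaces for $\pm\frac n2$ consist of the constants $\alpha\in\Lambda^{\rm even}$ and of the functions $x\cdot\beta$ with $\beta\in\Lambda^{\rm odd}$. The overall sign is immaterial, so assume that the constants belong to $+\frac n2$.

At the point $x=e_1$ put
$$Q=\tfrac1m\,s_1(s_2+\dots+s_{m+1}).$$
This is Clifford multiplication by a real 3-form, and $\|Q\|=1$. Let $\Omega$ span $\Lambda^{m+1}$. Put $\psi_0=1$. Put $\psi_1=\Omega$ for odd $m$, and $\psi_1=x\cdot\Omega$ for even $m$. At each point these two spinors span the subspace on which $Q^2=1$. Moreover
$$Q\psi_0=\psi_0,\qquad Q\psi_1=(-1)^{m+1}\psi_1,\qquad D_S\psi_i=\tfrac n2Q\psi_i .$$

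The operator $L_t=D_S-tQ$ is invertible for $0\le t<\frac n2$. If $L_{n/2}\psi=0$, equality holds throughout
$$\tfrac n2\|\psi\|\le\|D_S\psi\|=\tfrac n2\|Q\psi\|\le\tfrac n2\|\psi\|.$$
Thus $\psi=\alpha+x\cdot\beta$, $Q^2\psi=\psi$ and $Q\psi=\alpha-x\cdot\beta$. It follows that $Q\alpha=\alpha$ and $Q(x\cdot\beta)=-x\cdot\beta$ at every point. So $\psi$ is a constant linear combination of $\psi_0$ and $\psi_1$.

Their span is invariant under all $L_t$. On its orthogonal complement, $L_t$ is invertible for $0\le t\le t_1$, with some $t_1>\frac n2$. As a probe we use the inclusion of this span, multiplied by a function $\tau(t)\geq 0$ which vanishes only at $0$ and $t_1$. On the two lines, $u$ equals $(\mu-i\tau^2)/(\mu+i\tau^2)$, with $\mu=\frac n2-t$ and $\mu=(-1)^{m+1}(\frac n2-t)$ respectively. Each of these functions winds once around the circle.

Now rotate by $\mathrm{Sp}(1)$. The two lines give the Hopf bundle $H$ over $S^2$ and its inverse. The index over $[0,t_1]\times S^2$ is, up to sign, the generator of $K^1([0,t_1],\partial)$ times $H+(-1)^{m+1}H^{-1}$. Its Chern character is non-zero.

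Finally, cut off $Q$ and the probe near one point of $S^n$. These changes are small in $L^n$ and $L^2$ respectively, so the index is unchanged. Stereographic projection and the conformal covariance of the Dirac operator turn the family into one of the required form, with the same $u$. Kernels correspond because decay of order $|x|^{1-n}$ means a removable singularity on the sphere. $\square$

**Proof for $n=2m\ge6$.** Identify $D_0$ with a multiple of $\bar\partial+\bar\partial^*$, and let $\Sigma^+=\Lambda^{\rm even}$. Let $\varphi$ be a smooth non-decreasing function of $t=\log|x|^2$, equal to 0 for $t\le0$ and to 1 for $t\ge\delta$. In a frame with $e_1=x/|x|$ put, for $z\in\mathbb C$,
$$Q_z=c(d\varphi)\,(s_1\operatorname{Re}z+i\operatorname{Im}z)\,R,\qquad R=\prod_{a\ge2}\frac{1+s_a}2-\prod_{a\ge2}\frac{1-s_a}2 .$$
Only products of an odd number of the $s_a$ occur in $R$, so $Q_z$ takes values in $\mathcal P$. On $\Sigma^+$ we have
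$$Q_z=c(d\varphi)(z\pi+z'\pi'),$$
where $\pi$ projects onto $\Lambda^0$. For even $m$, $z'=\bar z$ and $\pi'$ projects onto $\Lambda^m$. For odd $m$, $z'=-z$ and $\pi'$ projects onto $x\cdot\Lambda^m$.

The operator $G$ changes degrees by one, so $\pi Gc(d\varphi)\pi'=0$. Hence $1+GQ_z$ is block triangular. One diagonal block is $1+zT$, where $T=\pi Gc(d\varphi)\pi$ is compact.

We locate a point at which $1+zT$ is singular. The equation $(1+zT)f=0$ says that $\tilde f=e^{z\varphi}f$ solves $\bar\partial^*(e^{-z\varphi}\bar\partial\tilde f)=0$.

Decompose under $\mathrm U(m)$ and write $\tilde f=v(t)\,p(x)$, where $p$ is a harmonic polynomial of bidegree $(k,l)$. With $b=m-1+k$ and $w=e^{-z\varphi}(\dot v+lv)$ the equation becomes
$$\dot v=-lv+e^{z\varphi}w,\qquad\dot w=bl\,e^{-z\varphi}v-bw .$$
A solution in $\mathcal H$ has $v$ constant for $t\le0$ and proportional to $e^{-(b+l)t}$ for $t\ge\delta$. There is no non-zero solution with $l=0$.

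For $l>0$, take $(v,w)=(1,l)$ at $t=0$. The condition at $t=\delta$ is the vanishing of the entire function $w(\delta)+be^{-z}v(\delta)$. As $\delta\to0$ this function tends locally uniformly to $l+be^{-z}$. Take $(k,l)=(0,m)$ and fix a small $\delta$. By Hurwitz's theorem $1+zT$ is singular at some $z_0$ with $\operatorname{Re}z_0<0$.

If $m$ is odd, $GQ_z$ is complex linear in $z$ and compact. The index over a small disc about $z_0$ is then a non-zero multiple of the Bott class, and we are done.

Let $m$ be even. The only other non-trivial diagonal block acts on $\Lambda^m$. It is the complex conjugate of $1+zT$, by means of an antilinear isomorphism of $\Sigma$ commuting with Clifford multiplication by vectors.

Let $N$ be the generalized kernel of $1+z_0T$. We claim that every bidegree occurring in $N$ satisfies $l>b$. For a solution at $z_0$ put $\theta=\varphi\operatorname{Re}z_0$ and
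$$I_\pm=e^{(b+l)t}\big(bl\,e^{-\theta}|v|^2\pm e^{\theta}|w|^2\big).$$
The differential equations give $\dot I_-=(b-l-\dot\theta)I_+$. The function $I_-$ tends to zero at both ends, while $-\dot\theta\ge0$ does not vanish identically. So $b\ge l$ is impossible.

Thus $l-k\ge m$ throughout $N$. The centre of $\mathrm U(m)$ acts on $p$ with weight $\pm(l-k)$ and on the line $\Lambda^0$ with weight $\pm m/2$. Its weights on $N$ are therefore non-zero and all have the same sign. The trace of a representation vanishes on $\mathfrak{su}(m)$, so the bundle over $S^2$ associated with $N$ has non-zero first Chern class.

Rotate the family by $\mathrm{Sp}(1)$ and restrict $z$ to a small disc about $z_0$. The index is the product of the Bott class with this bundle, plus the complex conjugate of that product. In degree 4 the two Chern characters are equal and non-zero. $\square$

**Proof for $n=4$.** We use a minimality argument. Compare [1], where variations of the metric are treated in this dimension.

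Identify $\Sigma^\pm$ with $\mathbb H$. The operators $(D_0+Q)^+$ are then
$$L_b=\sum_{\mu=0}^3i_\mu\partial_\mu+b,\qquad b\in C_c^\infty(\mathbb R^4,\mathbb H),\qquad(i_\mu)=(1,i,j,k).$$
They are right $\mathbb H$-linear and have index zero.

Both $x_0+ix_1+jx_2-kx_3$ and $\bar x/|x|^4$ are annihilated by $L_0$, and both have degree $-1$ on spheres. So there is a smooth $\psi$ which equals the first near $0$, equals the second near infinity, and vanishes only at $0$. Then $b=-(L_0\psi)\psi^{-1}$ is smooth with compact support, and $L_b\psi=0$.

Among all $b$ with $\ker L_b\ne0$, choose one with kernel of least dimension. Take non-zero $\psi_1\in\ker L_b$ and $\phi\in\ker L_b^*$. By unique continuation there is a ball $O$ on which neither vanishes. For $\eta\in C_c^\infty(O,\mathbb H)$ and small $t$, the potential
$$b_t=b-t(L_b\eta)(\psi_1+t\eta)^{-1}$$
has the solution $\psi_1+t\eta$. By minimality and semicontinuity, $\dim\ker L_{b_t}$ is constant. Therefore $\int\bar\phi\,\dot b_0\,\psi=0$ for every $\psi\in\ker L_b$.

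Write $\psi=\psi_1f$ on $O$. Then $\int\bar\phi(L_b\eta)f=0$. Since also $\int\bar\phi\,L_b(\eta f)=0$, we get
$$\sum_\mu i_\mu\,q\,\partial_\mu f=0\qquad\text{on }O\text{ for all }q\in\mathbb H .$$
As $\mathbb H\otimes\mathbb H^{\rm op}\cong\mathrm{End}_{\mathbb R}(\mathbb H)$, the function $f$ is constant. By unique continuation $\ker L_b=\psi_1\mathbb H$. Hence the cokernel is $\phi\mathbb H$.

Let $\chi\ge0$ be a non-zero bump function in $O$. Consider the potentials $b+\chi\,\phi\,q\,\bar\psi_1$ for $q$ in a small ball of $\mathbb H$. The finite-dimensional reduction from kernel to cokernel is $Cq+O(|q|^2)$ with $C>0$. So the family is invertible on the boundary of the ball, and its index is the Bott generator of $\tilde K(S^4)$. $\square$

## 6 Large Kernels

We now apply the Gluing Theorem to suitable configurations.

**Proof of Theorem 6.1 for even $n$.** We use the following form of the Porteous–Koschorke formula [15]. Let $K\to K'$ be a homomorphism of complex bundles of equal rank over a finite CW complex. If its kernel has dimension less than $k$ at every point, then
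$$\det\big(c_{k+a-b}(K'-K)\big)_{1\le a,b\le k}=0 .$$

Let $\alpha$ be the index class on $X$. It has rank zero. Choose the least $j\ge1$ with $\mathrm{ch}_j(\alpha)\neq0$. On the $2j$-skeleton $X'$ of $X$, the rational total Chern class of $-\alpha$ is $1+x$, with $x\ne0$ of degree $2j$ and $x^2=0$.

Given $l$, put $k=jl$ and $N=jl^2$. Take $Y=(X')^N$ with $N$ fixed centres. By Lemma 3.1 and Theorem 3.3 there is a bundle homomorphism $K\to K'$ over $Y$ whose kernel at $y$ is $\ker D^+_{g_y}$, and
$$c(K'-K)=\prod_{a=1}^N(1+x_a)=\exp(s),\qquad s=x_1+\dots+x_N .$$
We make the ranks equal by adding a trivial bundle. This changes the dimension of the kernels by at most $|\operatorname{ind}D^+|$.

The determinant splits into $j$ equal blocks, according to the residues of the indices modulo $j$. Each block equals
$$\det\Big(\frac{s^{\,l+a-b}}{(l+a-b)!}\Big)_{1\le a,b\le l}=s^{\,l^2}\prod_{i=0}^{l-1}\frac{i!}{(l+i)!}.$$
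Since $s^N=N!\,x_1\cdots x_N\ne0$, the determinant does not vanish. Hence $\dim\ker D^+_{g_y}\ge k-|\operatorname{ind}D^+|$ for some $y$. $\square$

For odd $n$ we need some preparation. Let $u$ be a unitary automorphism of a Hermitian bundle $W$ over a finite CW complex $Y$. Let $W_u$ be its mapping torus, a bundle over $S^1\times Y$, and put $\xi=[W_u]-[W]$. Define $x_m(u)\in H^{2m-1}(Y)$ by
$$c_m(\xi)=\omega\times x_m(u),$$
where $\omega$ generates $H^1(S^1)$. These classes are homotopy invariant. They are additive under direct sums, because $\omega^2=0$. Rationally they are non-zero multiples of the components of the Chern character.

The next lemma is Müller's obstruction [19]. Its proof works with any coefficients.

**Lemma 6.3.** *If $\dim\ker(u_y+1)<k$ for all $y$, then every product of $k$ classes $x_m(u)$ vanishes.*

**Proof.** By compactness some arc about $-1$ contains fewer than $k$ eigenvalues of each $u_y$. Choose $k$ distinct points $\zeta_i$ in this arc. The open sets $\{y:\zeta_i\notin\operatorname{spec}u_y\}$ cover $Y$, and on each of them $u$ is homotopic to the identity. So the $i$-th factor lifts to the cohomology relative to the $i$-th set, and the product is zero. $\square$

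Fixed centres produce no classes of new degrees. We obtain such classes by letting $p$ copies of a configuration move around one another. The resulting construction is a Dyer–Lashof operation, and the next lemma is a special case of Kochman's computation for the unitary group [14]. We give a direct proof.

We need one theorem of F. Cohen [8, Theorem 8.2]; see also [7]. Let $p$ be an odd prime, and let $\mathrm{Conf}_p$ be the space of ordered $p$-tuples of distinct points in $\mathbb R^2$. Then
$$H^i(B\mathbb Z_p;\mathbb F_p)\to H^i(\mathrm{Conf}_p/\mathbb Z_p;\mathbb F_p)$$
is injective for $i\le p-1$.

**Lemma 6.4.** *Let $p$ be an odd prime and use coefficients in $\mathbb F_p$. If a configuration has $x_m(u^Y)\ne0$, then there is a configuration with $x_{mp}(u^{Y'})\ne0$.*

**Proof.** Let $t$ generate $H^2(B\mathbb Z_p)$. By Cohen's theorem there are a finite invariant subcomplex $C\subset\mathrm{Conf}_p$ and a class $e\in H_{p-1}(C/\mathbb Z_p)$ with $\langle t^{(p-1)/2},e\rangle\ne0$.

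Put $Y'=C\times_{\mathbb Z_p}Y^p$. Over the point $[\zeta_1,\dots,\zeta_p;y_1,\dots,y_p]$ place a small homothetic copy of the configuration $y_i$ at each $\zeta_i\in\mathbb R^2\subset\mathbb R^n$. This defines a configuration over $Y'$.

Choose a cellular cycle $z$ of degree $2m-1$ with $\langle x_m(u^Y),z\rangle\ne0$. Since $p$ is odd, $z^{\otimes p}$ is an invariant cycle of $Y^p$. It defines a class $e\otimes z^{\otimes p}\in H_{2mp-1}(Y')$.

Let $\xi^{[p]}$ be the class on $E\mathbb Z_p\times_{\mathbb Z_p}(S^1\times Y)^p$ given by the direct sum of the $p$ copies of $\xi$. The diagonal of $S^1$ induces a map
$$\Delta:S^1\times Y'\to E\mathbb Z_p\times_{\mathbb Z_p}(S^1\times Y)^p ,$$
and $\Delta^*\xi^{[p]}$ is the class $\xi'$ belonging to $u^{Y'}$.

We claim that $\Delta_*\big([S^1]\times(e\otimes z^{\otimes p})\big)$ is a non-zero multiple of the class $([S^1]\times z)^{\times p}$ in a fibre. Tensoring with the invariant cycle $z^{\otimes p}$ is natural for equivariant maps. So it suffices to show that the image of $[S^1]\times e$ in $E\mathbb Z_p\times_{\mathbb Z_p}T^p$ is a non-zero multiple of $[T^p]$.

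The standard cellular complex of $T^p$ has zero differential. As a $\mathbb Z_p$-module it is trivial in degrees $0$ and $p$, and free in between. Hence
$$H_p(E\mathbb Z_p\times_{\mathbb Z_p}T^p)=H_p(B\mathbb Z_p)\oplus\mathbb F_p[T^p].$$
The image of $[S^1]\times e$ has no component in the first summand, because the map to $B\mathbb Z_p$ factors through $C/\mathbb Z_p$.

To see that the image is non-zero, pull back the equivariant Thom class of the fixed point $0\in T^p$. The result is $\omega$ times the Euler class of the reduced regular representation. This Euler class is $\pm(\frac{p-1}2)!\,t^{(p-1)/2}$, and it pairs non-trivially with $e$. The claim follows.

By the Whitney sum formula, $\langle c_{mp}(\xi'),[S^1]\times(e\otimes z^{\otimes p})\rangle$ is therefore a non-zero multiple of $\langle c_m(\xi),[S^1]\times z\rangle^p\neq0$. $\square$

**Proof of Theorem 6.1 for odd $n$.** Our family is essential, so some $x_m(u)$ pairs non-trivially with an integral homology class of $X$. Choose an odd prime $p$ which does not divide this number.

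Start with $Y_0=X$ and a single centre. Lemma 6.4 gives configurations $Y_0,\dots,Y_{k-1}$ with $x_{m_i}(u^{Y_i})\neq0$ mod $p$, where $m_i=mp^i$. Replace $Y_i$ by its $(2m_i-1)$-skeleton. Place these configurations in disjoint balls to obtain a configuration over $Y=Y_0\times\dots\times Y_{k-1}$.

By additivity, $x_{m_i}(u^Y)$ is the sum of the corresponding classes of the factors. In a non-zero term of the product $x_{m_0}\cdots x_{m_{k-1}}$, the last class must come from $Y_{k-1}$, where it fills the top degree. The preceding class must then come from $Y_{k-2}$, and so on. Therefore
$$x_{m_0}(u^Y)\cdots x_{m_{k-1}}(u^Y)=x_{m_0}(u^{Y_0})\times\dots\times x_{m_{k-1}}(u^{Y_{k-1}})\ne0 .$$
The constant summand $u_0$ in Theorem 3.3 does not affect these classes. By Lemmas 6.3 and 3.1, $\dim\ker D_{g_y}\ge k$ for some $y\in Y$. $\square$

**Proof of Corollary 6.2.** Clearly (a) implies (b), and Theorem 6.1 shows that (b) implies (c). If (c) holds, then $D^{E\otimes F}$ is a direct summand of $d+\delta$ on $F$-valued forms. The kernel dimensions of the summands are upper semicontinuous functions on the connected space of metrics. By Hodge theory their sum is the constant $\dim H^*(M;F)$. Hence each of them is constant. $\square$

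The cohomology theory behind Lemma 6.4 is developed in [9].
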